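\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\bA}{\mathbf{A}}
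\newcommand{\bD}{\mathbf{D}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\aone}{\alpha^{(1)}_\Phi}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Lie}{Lie}

\title[Lagrangian Subalgebras and Representation Growth]{Arithmetic Groups, Lagrangian Subalgebras,\\ and the Degree of Representation Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Avni, Klopsch, Onn and Voll proved that the degree of representation growth of an arithmetic group with the weak Congruence Subgroup Property is a constant $\alpha_\Phi$ attached to its absolute root system~$\Phi$. This constant was known only in types $A_1$ and $A_2$, and was otherwise known to lie between $1/15$ and~$2$.

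We express $\alpha_\Phi$ through a compactification of the Lie algebra by Lagrangian subalgebras, and we compute it whenever the Coxeter number $h$ is at most~$7$. For instance, $\SL_d(\Z)$ has degree $2/(d-1)$ for $3\le d\le 7$; this formula fails for every $d\ge 9$. For all remaining root systems we prove $\frac14-\frac2h<\alpha_\Phi<\frac25+\frac5{2h}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Results}

\subsection{Background and Motivation}
For a group $\Gamma$, let $R_n(\Gamma)$ count its irreducible complex representations of dimension at most $n$, continuous ones if $\Gamma$ is topological. The degree of representation growth
\[
\alpha(\Gamma)=\limsup_{n\to\infty}\frac{\log R_n(\Gamma)}{\log n}
\]
is the abscissa of convergence of $\zeta_\Gamma(s)=\sum_{\pi\in\Irr(\Gamma)}(\dim\pi)^{-s}$. We are interested in infinite arithmetic groups $\Gamma=\bH(O_S)$, where $O_S$ is a ring of $S$-integers in a number field and $\bH$ is connected, simply connected and absolutely almost simple. We assume that $\Gamma$ has the weak Congruence Subgroup Property, i.e., that its congruence kernel is finite.

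Avni~\cite{A} proved that $\alpha(\Gamma)$ is rational. The main theorem of Avni, Klopsch, Onn and Voll \cite[Theorem~1.1]{AKOV} says that $\alpha(\Gamma)=\alpha_\Phi$ depends only on the absolute root system $\Phi$ of~$\bH$. They raise the problem of finding these constants. To our knowledge the only values on record are $\alpha_{A_1}=2$, by Larsen and Lubotzky~\cite{LL}, and $\alpha_{A_2}=1$, by~\cite{AKOV1}. In general one knows that
\begin{equation}\label{eq:old}
1/15\le\alpha_\Phi\le 2 .
\end{equation}
The lower bound is \cite[Theorem~8.1]{LL}. The upper bound rests on the link, found by Aizenbud and Avni \cite{AA1,AA2}, with rational singularities of representation varieties of surface groups. It was obtained by Budur~\cite{B} in type~$A$ and by Herbig, Schwarz and Seaton~\cite{HSS} in all types. That method bounds $\alpha_\Phi$ by $2g-2$ for a genus $g\ge2$, so it stops at~$2$.

\subsection{Discussion of Main Results}
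Let $\Phi$ be an irreducible root system of rank $r$ and Coxeter number $h$, with $\kappa=rh/2$ positive roots. Let $\fg$ be the corresponding simple Lie algebra and put $N=\dim\fg$.

\begin{thm}\label{thm:exact}
If $h\le 7$, then $\alpha_\Phi=(r+1)/\kappa$. Explicitly,
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccccccccccc}
\Phi&A_1&A_2&A_3&A_4&A_5&A_6&B_2&B_3&C_3&D_4&G_2\\\hline
\alpha_\Phi&2&1&\frac23&\frac12&\frac25&\frac13&\frac34&\frac49&\frac49&\frac5{12}&\frac12
\end{array}
\]
\end{thm}

\begin{thm}\label{thm:bounds}
Suppose that $h\ge 8$, and let $\theta$ be the highest root. For every non-zero dominant coweight $y$,
\[
\frac{1+\sum_{\beta>0}\beta(y)}{\theta(y)\,N}\ \le\ \alpha_\Phi\ \le\ \frac{2h+8}{5h+2}+\frac1h .
\]
In particular, $\frac14-\frac2h<\alpha_\Phi<\frac25+\frac5{2h}$.
\end{thm}

The lower bound exceeds $(r+1)/\kappa$ for a suitable $y$ whenever $h\ge9$ and $\Phi\ne B_5$. Thus Theorem~\ref{thm:exact} covers all root systems for which its formula is true, apart possibly from $A_7,B_4,C_4,D_5$ and~$B_5$.

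\begin{cor}\label{cor:main}
If $\Phi\ne A_1,A_2$, then $3/16\le\alpha_\Phi\le3/4$. Moreover,
\[
\alpha(\SL_d(\Z))=\frac2{d-1}\quad(3\le d\le7),\qquad
\frac14<\alpha(\SL_d(\Z))<\frac25+\frac5{2d}\quad(d\ge8).
\]
\end{cor}

We also obtain a local version. Its second assertion was known in types $A_1$ and $A_2$ \cite{J,AKOV1}, for $\SL_4$ by work of Zordan~\cite{Z}, and for anisotropic groups~\cite{LL}.

\begin{thm}\label{thm:local}
Let $U$ be a compact open subgroup of an absolutely almost simple group of type $\Phi$ over a $p$-adic field. Then $\alpha(U)\le\frac{2h+8}{5h+2}$. If $h\le6$, then $\alpha(U)=2/h$.
\end{thm}

We do not determine $\alpha_\Phi$ for any $\Phi$ with $h\ge8$. We expect the lower bounds to be the truth in type $A$, that is,
\[
\alpha(\SL_d(\Z))=\max\Big\{\frac2{d-1},\ \frac{\lfloor d^2/4\rfloor+1}{d^2-1}\Big\},
\]
which tends to $1/4$. This remains a conjecture for $d\ge 8$.

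The proofs have three steps. First we compactify $\fg$ and show that $\alpha_\Phi+2$ is the largest of certain ratios attached to the boundary divisors (Theorem~\ref{thm:formula}). This number is the exponent in Manin's conjecture for the compactification, as computed by Chambert-Loir and Tschinkel~\cite{CT}. Next we show that an extremal divisor contains a point with a semistability property (Theorem~\ref{thm:ss}), of the kind that Paul~\cite{P} calls semistability of pairs. Finally we test this property with well-chosen cocharacters. For large $h$ these come from the theory of Kempf and Ness \cite{K,KN}, applied inside the loop algebra, and the estimate is a Casimir computation in the spirit of Kostant~\cite{Ko}. For small $h$ they come from $\mathfrak{sl}_2$-triples. The lower bound sharpens the construction of Larsen and Lubotzky, who saw that the growth of the Bruhat--Tits building produces many representations \cite[Sections~8 and~11]{LL}.

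\medskip
\noindent\textbf{Organization.} Section~\ref{sec:red} states three technical theorems and derives the main results from them. The first is proved in Section~\ref{sec:orbits}. The other two are proved in Sections~\ref{sec:lag} and~\ref{sec:cartan}, using the semistability theorem of Section~\ref{sec:ss}.

\medskip
\noindent\textbf{Notation.} We write $\bG$ for the simply connected Chevalley group of type $\Phi$, $\bT$ for a split maximal torus, $\ft$ for its Lie algebra, and $\langle\cdot,\cdot\rangle$ for the Killing form. The dual Coxeter number is $h^\vee$. Non-zero adjoint orbits have dimension at least $2h^\vee-2$, and $2h^\vee-2\ge h$. For a Levi subsystem $\Psi\subset\Phi$, let $c(\Psi)$ be its corank and $\kappa(\Psi)$ the number of positive roots outside~$\Psi$. By \cite[Lemma~2.5]{LS},
\begin{equation}\label{eq:LS}
c(\Psi)\le\frac2h\,\kappa(\Psi).
\end{equation}
We put $\aone=\max_{\Psi\ne\Phi}\,(c(\Psi)+1)/\kappa(\Psi)$. Constants implied by $\ll$ and $\asymp$ never depend on the residue field.

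\section{Reduction of the Main Results to Three Theorems}\label{sec:red}

\subsection{Two compactifications}
Let $\fd=\fg[\eps]/(\eps^2)$, with the invariant form $B$ that takes the coefficient of $\eps$ in the Killing form. For $x\in\fg$, the subspace
\[
\fl_x=\{b+\eps[x,b]\mid b\in\fg\}
\]
is a Lagrangian subalgebra of $\fd$; the variety of all such subalgebras is studied in~\cite{EL}. The group $\bD=(\bG\times\mathbb G_{\mathrm m})\ltimes\fg$ acts on $\fg$ by conjugation, scaling and translation. It acts on $\fd$ by letting $\mathbb G_{\mathrm m}$ scale $\eps$ and $x\in\fg$ act as $1+\eps\ad x$. For a basis $(b_j)$ of $\fg$, the Pl\"ucker vector $v(x)=\bigwedge_j(b_j+\eps[x,b_j])$ is $\bD$-equivariant. Its coordinates are the minors of $\ad x$.

By equivariant resolution of singularities there is a smooth projective $\bD$-variety $Y\supset\fg$ such that $Y\smallsetminus\fg=\bigcup_iE_i$ is a divisor with simple normal crossings and $x\mapsto\fl_x$ extends to a morphism on~$Y$. Let
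\[
\rho_i,\qquad 2\lambda_i,\qquad n_i
\]
be the orders of the poles along $E_i$ of the volume form $dx$, of $v(x)$, and of~$x$. Then $n_i\ge1$. The leading coefficient of $\ad x$ has rank at least $2h^\vee-2$, so
\begin{equation}\label{eq:level}
\lambda_i\ge n_i(h^\vee-1).
\end{equation}
We set $a_0=\max_i(\rho_i-1)/\lambda_i$. This is the largest such ratio over all divisors at infinity, on any model. It therefore depends only on~$\Phi$.

Similarly, give $\bG/\bT$ an invariant volume form $dg$ and the equivariant map $v_\bT(g)=\Ad(g)(t_1\wedge\dots\wedge t_r)$, where $(t_j)$ is a basis of~$\ft$. Choose a smooth projective equivariant compactification, with simple normal crossings boundary, to which $g\mapsto\Ad(g)\ft$ extends. Along the boundary divisors, $dg$ and $v_\bT$ have poles of orders $\rho_j'$ and $\lambda_j'>0$; see Lemma~\ref{lem:levi}. We set $a_\bT=\max_j(\rho_j'-1)/\lambda_j'$.

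Fix a number field $K$ over which $Y$ and all $E_i$ are defined. For a prime $\fp$ of $K$, let $F=K_\fp$, with valuation ring $\fo$ and residue field $\F_q$, and put $L=\fg(\fo)$. For almost all $\fp$ the Killing form is perfect on $L$ and identifies $\fg(F)/L$ with the Pontryagin dual of~$L$. We only use such primes. Define
\[
H(x)=\big|L:\{b\in L\mid[x,b]\in L\}\big|^{1/2}=\|v(x)\|^{1/2},\qquad
Z_\fp(s)=\sum_{0\ne x\in\fg(F)/L}H(x)^{-s-2}.
\]

\begin{thm}\label{thm:formula}
\textup{(1)} We have $\alpha_\Phi=\max_i\rho_i/\lambda_i-2$, and this is the abscissa of convergence of $\sum_\fp Z_\fp(s)$.

\textup{(2)} We have $\alpha_\Phi\ge\aone$. If $n_i=1$, then $\rho_i/\lambda_i\le2+\aone$.

\textup{(3)} Every group $U$ as in Theorem~\textup{\ref{thm:local}} satisfies $\alpha(U)\le a_0-2$.
\end{thm}

\begin{thm}\label{thm:a0}
For every $\Phi$ we have $a_0\le2+\frac{2h+8}{5h+2}$.
\end{thm}

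\begin{thm}\label{thm:aT}
If $h\le7$, then $a_\bT\le7/3$.
\end{thm}

\subsection{Proofs of the main results}
The next proposition compares the two compactifications.

\begin{prop}\label{prop:compare}
We have $a_0\le\max\{2+2/h,\,a_\bT\}$ and $\alpha_\Phi+2\le\max\{2+\aone,\,a_\bT\}$.
\end{prop}

\begin{proof}
The map $\bG/\bT\times\ft\to\fg$, $(g,y)\mapsto x=\Ad(g)y$, is generically finite. Up to a constant it pulls $dx$ back to $\prod_{\beta>0}\beta(y)^2\,dg\,dy$. Fix $i$ and extend the valuation $\operatorname{ord}_{E_i}$ to the function field of $\bG/\bT\times\ft$, keeping its normalization. Let $u_\beta$ and $k\ge0$ be the pole orders of $\beta(y)$ and $v_\bT(g)$. Put $\delta=\sum_{\beta>0}u_\beta$ and $u_0=\max_\beta u_\beta$.

Constant vector fields on $\fg$ are tangent to $E_i$. Hence they do not increase pole orders, in the function field of $\fg$ or in a finite extension of it. The gradient of $\beta(y)$, as a function of $x$, is $\Ad(g)t_\beta$, where $t_\beta\in\ft$ is dual to~$\beta$. So this vector has pole order at most $u_\beta$. Its Killing norm is a non-zero constant, and $x=\sum_\beta\beta(y)\Ad(g)t_\beta$. It follows that
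\[
u_\beta\ge0\qquad\text{and}\qquad n_i\le2u_0 .
\]
The sets $\Psi_u=\{\beta\mid u_\beta\le u\}$ form a chain of Levi subsystems. Choose roots $\beta_1,\dots,\beta_r$ that form a basis of $\ft^*$ adapted to this chain. Then
\[
w:=\sum_ju_{\beta_j}=\int_0^{u_0}c(\Psi_u)\,du,\qquad\delta=\int_0^{u_0}\kappa(\Psi_u)\,du .
\]

The pole order of $dx$ relative to logarithmic forms is $\rho_i-1$, and this is unchanged in a finite extension. Logarithmic forms pull back to logarithmic forms. Hence $dg$ contributes at most $a_\bT k$, and $dy$, which is a multiple of $\prod_j\beta_j\bigwedge_jd\log\beta_j$, contributes at most~$w$. Furthermore, the vector of $2\kappa\times2\kappa$ Pfaffians of the form $\langle x,[\cdot,\cdot]\rangle$ is $\prod_{\beta>0}\beta(y)\cdot v_\bT(g)$, up to a fixed linear isomorphism. Therefore
\[
\rho_i-1\le2\delta+w+a_\bT k,\qquad\lambda_i\ge\delta+k .
\]
By~\eqref{eq:LS} we have $w\le2\delta/h$, which proves the first inequality.

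If $n_i\ge2$, then $u_0\ge1$, and so $w+1\le\int_0^{u_0}(c(\Psi_u)+1)\,du\le\aone\delta$. Thus $\rho_i\le(2+\aone)\delta+a_\bT k$. Divisors with $n_i=1$ are covered by Theorem~\ref{thm:formula}(2), and the second inequality follows from Theorem~\ref{thm:formula}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We check that $\aone$ is attained at $\Psi=\varnothing$. In type $A_{d-1}$, a Levi subsystem with $j\ge2$ blocks has $c(\Psi)+1=j$ and $\kappa(\Psi)\ge(j-1)(2d-j)/2$. The required inequality then reduces to $(j-2)(d-j)\ge0$. In the other types, the least values of $\kappa(\Psi)$ for $c(\Psi)=1,\dots,r$ are
\[
B_2\colon3,4;\qquad G_2\colon5,6;\qquad B_3,C_3\colon5,8,9;\qquad D_4\colon6,9,11,12 .
\]
So $\aone=(r+1)/\kappa$ in all cases, and this is at least $1/3$. Now combine Theorem~\ref{thm:aT}, Proposition~\ref{prop:compare} and Theorem~\ref{thm:formula}(2).
\end{proof}

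\begin{proof}[Proof of Theorem~\ref{thm:local}]
The upper bounds follow from Theorem~\ref{thm:formula}(3), Theorems \ref{thm:a0} and~\ref{thm:aT}, and Proposition~\ref{prop:compare}. The inequality $\alpha(U)\ge2/h$ is \cite[Proposition~6.6]{LL}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounds} and Corollary~\ref{cor:main}]
If $n_i\ge2$, then $\lambda_i\ge h$ by~\eqref{eq:level}, so $\rho_i/\lambda_i\le a_0+1/h$. If $n_i=1$, then $\rho_i/\lambda_i-2\le\aone\le4/h$, by~\eqref{eq:LS} and because $\kappa(\Psi)\ge h/2$. As $h\geq8$, Theorem~\ref{thm:a0} gives the upper bound.

For the lower bound put $k=\theta(y)$ and $m=\sum_{\beta>0}\beta(y)$, and let $\varpi$ be a uniformizer of~$F$. Let $\Omega\subset L$ consist of the elements with split regular semi-simple reduction. Its volume is $\gg1$. There are at least $q^m$ lattices $gL$ with $g\in\bG_{\mathrm{ad}}(\fo)\,y(\varpi)\,\bG_{\mathrm{ad}}(\fo)$. For each of them, $\varpi^kgL$ is a sublattice of $L$ of index $q^{kN}$.

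Let $x\in\varpi^{-2k}g\Omega$. The form $\langle x,[\cdot,\cdot]\rangle$ is integral on $\varpi^kgL$, so $H(x)\le q^{kN}$. Moreover, $gL$ corresponds to a vertex in the apartment of the torus that centralizes~$x$. An apartment has boundedly many vertices at a given distance from the base point. So $x$ lies in boundedly many of the sets $\varpi^{-2k}g\Omega$, and their union has volume $\gg q^{m+2kN}$. Hence $Z_\fp(s)\gg q^{m-skN}$, and $\sum_\fp Z_\fp(s)$ diverges at $s=(m+1)/(kN)$.

For fundamental coweights, in Bourbaki's numbering, this yields the following bounds.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|cccccccc}
\Phi&A_{d-1}&B_r&C_r&D_r&E_6&E_7&E_8&F_4\\\hline
y&\omega_{\lfloor d/2\rfloor}&\omega_r&\omega_r&\omega_r&\omega_1&\omega_7&\omega_1&\omega_4\\
\alpha_\Phi\ge&\frac{\lfloor d^2/4\rfloor+1}{d^2-1}&\frac{r^2+1}{4r^2+2r}&\frac{r^2+r+2}{4r^2+2r}&\frac{r^2-r+2}{4r^2-2r}&\frac{17}{78}&\frac{28}{133}&\frac3{16}&\frac{23}{104}
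\end{array}
\]
The remaining assertions can be read off from this table, the upper bound and Theorem~\ref{thm:exact}.
\end{proof}

\section{Counting Representations by Coadjoint Orbits}\label{sec:orbits}

In this section we prove Theorem~\ref{thm:formula}. The orbit method does not apply to $\bG(\fo)$ itself, but it gives the correct order of magnitude.

\subsection{Algebraic groups over finite fields}
Fix $s>0$ and a bound on the complexity of the groups involved, i.e., on the size of the matrices and the degrees of the defining equations. We use stabilizers, unipotent radicals, exponential maps and Levi decompositions. By noetherian induction on the parameter space, in all sufficiently large characteristics these behave as in characteristic~$0$ and have bounded complexity. In this subsection Lie algebras stand for their $\F_q$-points. We write $\fh_x$ for the stabilizer of $x\in\fh^*$.

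\begin{lem}\label{lem:orbit}
Let $\bH$ be a linear algebraic group over $\F_q$, of bounded complexity and large characteristic. Let $\bU$ be a connected unipotent normal subgroup, and let $\xi\in\fu^*$ be $\bH$-invariant. Let $\chi_\xi$ be the corresponding linear character of $\bU(\F_q)$. Then
\[
\sum_{\pi\in\Irr(\bH(\F_q)\mid\chi_\xi)}(\dim\pi)^{-s}\ \asymp\sum_{x\in\fh^*,\ x|_\fu=\xi}|\fh:\fh_x|^{-1-s/2},
\]
where the first sum runs over the irreducible representations lying above $\chi_\xi$.
\end{lem}

\begin{proof}
We use induction on $\dim\bH/\bU$. Passing to a subgroup of bounded index changes the left-hand side by a bounded factor, so we may assume that $\bH$ is connected.

Suppose that $\bU$ is the unipotent radical. By a Levi decomposition, $\chi_\xi$ and $\xi$ extend to characters of $\bH(\F_q)$ and~$\fh$. So we may assume that $\bH$ is reductive and $\bU=1$. Up to isogeny, $\bH$ is the product of a torus of dimension $z$ and of restrictions of scalars of absolutely simple groups. Say that these are defined over $\F_{q_j}$, with rank $r_j$ and $\kappa_j$ positive roots. Both sides are then
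\[
\asymp q^z\prod\nolimits_j\big(1+q_j^{\,r_j-\kappa_js}\big).
\]
For the left-hand side, apply \cite[Theorem~3.1]{AKOV}, which gives $\asymp1+q_j^{r_j-\kappa_js}$ for each absolutely simple group, to the simply connected cover for an upper bound and to the adjoint quotient for a lower bound. For the right-hand side, consider the elements of a simple Lie algebra whose orbits have dimension $2m$. They form a union of decomposition classes, of dimensions $2m+c(\Psi)$ with $\kappa(\Psi)\le m$. By~\eqref{eq:LS}, the zero orbit and the regular semi-simple elements dominate the sum.

Otherwise, let $\bA/\bU\ne1$ be the center of the unipotent radical of $\bH/\bU$. Consider the invariant alternating form $\xi([\cdot,\cdot])$ on $\fa/\fu$.

\emph{Case 1: the form is degenerate.} Replace $\fa/\fu$ by the radical. The irreducible characters of $\bA(\F_q)$ above $\chi_\xi$ are then the linear characters $\chi_{\xi'}$, where $\xi'\in\fa^*$ extends~$\xi$. Let $\bH'\supset\bA$ be the stabilizer of $\xi'$. The index of $\bH'(\F_q)$ in $\bH(\F_q)$ is $\asymp|\fh:\fh'|$. If $x$ extends $\xi'$, then $\fh'$ is the orthogonal space of $\fa$ for the form $x([\cdot,\cdot])$, and it contains~$\fa$. Hence $|\fh:\fh_x|=|\fh:\fh'|^2\,|\fh':\fh'_x|$. Using Clifford theory on the left, we see that each side is $\asymp$ the sum over $\xi'$ of $|\fh:\fh'|^{-1-s}$ times the same side for $(\bH',\bA,\xi')$. Induction applies.

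\emph{Case 2: the form is non-degenerate, of rank $2m$.} The $q^{2m}$ extensions of $\xi$ to $\fa$ are conjugate under $\bA(\F_q)$. Let $\bH'$ be the stabilizer of one of them. Then $\bH=\bH'\bA$ and $\bH'\cap\bA=\bU$. There is a unique irreducible representation of $\bA(\F_q)$ above $\chi_\xi$, of dimension $q^m$. It extends to $\bH'(\F_q)\ltimes\bA(\F_q)$ by the Weil representation~\cite{G}. Tensoring with this extension gives a bijection from $\Irr(\bH'(\F_q)\mid\chi_\xi)$ to $\Irr(\bH(\F_q)\mid\chi_\xi)$. If $x$ restricts to the chosen extension, then $\fh/\fu$ is the orthogonal sum of $\fh'/\fu$ and $\fa/\fu$. So each side equals $q^{-ms}$ times the same side for $(\bH',\bU,\xi)$, and induction applies again.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:formula}}
Put $a=s+2$. Suppose that $Y$ has good reduction at $\fp$. Consider the points of $Y(\fo)$ that meet exactly the divisors $E_i$, $i\in I$, with multiplicities $k_i\ge1$. On this set $H=q^{\sum k_i\lambda_i}$. Its volume is $\ll q^{\sum k_i(\rho_i-1)}$, and by the Lang--Weil estimates this is the exact order if $|I|=1$. This is the usual computation for Igusa integrals; see \cite{D,CT}. Thus, for $a>a_0$,
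\begin{equation}\label{eq:denef}
Z_\fp(s)\asymp\sum\nolimits_iq^{\rho_i-1-a\lambda_i}.
\end{equation}
The same holds if $F$ is replaced by $\F_q((t))$. For either choice of fields, $\sum_\fp Z_\fp(s)$ converges precisely when $a>\max_i\rho_i/\lambda_i$. Note that this maximum is strictly larger than~$a_0$.

By \cite[Theorems~1.4 and~1.5 and Section~2]{AKOV}, $\alpha_\Phi$ is the abscissa of convergence of $\sum_\fp(\zeta_{\bG(\fo)}(s)-1)$, and finitely many primes may be omitted. Say that $x$ has \emph{level} $n$ if $n$ is minimal with $\varpi^nx\in L$. Say that a representation has level $n$ if $n$ is minimal such that it factors through $\bG(\fo/\varpi^n)$. Let $Z_{\fp,n}$ and $\zeta_{\fp,n}$ be the partial sums of level~$n$. Fix $s>0$ with $a>a_0$.

\emph{Large levels.} An element of level $n$ has $H(x)\ge q^n$. Choose $a'$ with $a_0<a'<a$. Then \eqref{eq:denef}, applied at $a'$, gives
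\[
\sum\nolimits_{n>n_0}Z_{\fp,n}(s)\ll q^{-(a-a')n_0}.
\]
The orbit method \cite{J,AKOV1} applies to the first congruence subgroup, which has index at most $q^N$. It attaches to $x$ a representation of dimension $H(\varpi^2x)\ge q^{-N}H(x)$. So $\sum_{n>n_0}\zeta_{\fp,n}(s)\le q^C\sum_{n>n_0}Z_{\fp,n}(s)$, with $C$ independent of $n_0$ and~$\fp$. For large $n_0$, all these tails are summable over~$\fp$.

\emph{Levels $2\le n\le n_0$.} Hadas~\cite{H} proved that, for fixed $n$ and large residue characteristic, the groups $\bG(\fo/\varpi^n)$ and $\bG(\F_q[t]/(t^n))$ have isomorphic complex group algebras. The second group consists of the $\F_q$-points of a fixed algebraic group $\bH$. Let $\bA$ be its last congruence subgroup. Argue as in Case~1 above, summing only over $\xi'\ne0$, and apply Lemma~\ref{lem:orbit}. We obtain $\zeta_{\fp,n}(s)\asymp Z_{\fp,n}(s)$, where the right-hand side is formed over $\F_q((t))$.

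\emph{Level one.} Both $Z_{\fp,1}(s)$ and $\zeta_{\fp,1}(s)$ are
\[
\asymp\sum\nolimits_{\Psi\ne\Phi}q^{c(\Psi)-\kappa(\Psi)s}+O\big(q^{-(h^\vee-1)s}\big).
\]
For $Z_{\fp,1}$ this follows from the dimensions of decomposition classes; the error term accounts for nilpotent elements. For $\zeta_{\fp,1}$ it follows from Lusztig's Jordan decomposition; see \cite[Section~3.1]{AKOV}. Here the error term accounts for the boundedly many non-trivial characters in the series of isolated elements, whose degrees are $\gg q^{h^\vee-1}$ by~\cite{LaS}. The subsystem $\Psi=\theta^\perp$ has $\kappa(\Psi)=2h^\vee-3$, so $1/(h^\vee-1)<\aone$. Hence both level-one sums over $\fp$ converge precisely when $s>\aone$.

In particular $\max_i\rho_i/\lambda_i\ge2+\aone>2$. For $s>\max\{0,a_0-2\}$ we have shown that $\sum_\fp(\zeta_{\bG(\fo)}(s)-1)$ and $\sum_\fp Z_\fp(s)$ converge together. This proves (1) and the first claim of~(2). If $n_i=1$, the points that meet $E_i$ transversally at a general point have level one. So $Z_{\fp,1}(s)\gg q^{\rho_i-1-a\lambda_i}$, which gives the second claim.

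For (3), pass to a small uniform subgroup of~$U$. By the orbit method, $\alpha(U)+2$ is the abscissa of convergence of $\int\|v(x)\|^{-a/2}dx$, taken over the Lie algebra of $U$. Construct $Y$ for this form of $\fg$, over the given $p$-adic field. The integral converges as soon as $a\lambda_i>\rho_i-1$ for all geometric boundary components, that is, for $a>a_0$. \qed

\section{Semistability on an Extremal Divisor}\label{sec:ss}

From now on the ground field is $\C$. Let $\nu$ be a cocharacter of an algebraic group, and let $V$ be a subspace of a module for this group. We write $\gr V=\lim_{t\to0}\nu(t)V$ for the span of the lowest weight components of the elements of~$V$. We write $\wt_\nu(V)$ for the sum of the weights of $\nu$ on $\gr V$. These notions extend to real cocharacters.

\begin{thm}\label{thm:ss}
Let a connected linear algebraic group $\bH$ act on a smooth projective variety $Y$, preserving a simple normal crossings divisor $\Delta$. On $Y\smallsetminus\Delta$, let $\omega$ be a volume form with $g^*\omega=\det(\Ad g)\,\omega$, and let $v$ be a nowhere vanishing equivariant map to an $\bH$-module $W$. Suppose that $v$ induces a morphism $\iota\colon Y\to\mathbb P(W)$. Let $\rho_E$ and $\lambda_E>0$ be the pole orders of $\omega$ and $v$ along the components $E$ of $\Delta$, and put $a=\max_E(\rho_E-1)/\lambda_E$.

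Then there is a line $y\in\iota(\Delta)$ whose stabilizer $\fq_y\subset\Lie\bH$ satisfies
\[
\wt_\nu(\fq_y)\ge a\wt_\nu(y)\qquad\text{for all cocharacters $\nu$ of $\bH$.}
\]
\end{thm}

\begin{proof}
Let $E$ attain the maximum, and choose $m>0$ with $ma\in\Z$. Then $\sigma=\omega^m\otimes v^{-ma}$ is a regular section of $\mathcal O(m(K_Y+\Delta))\otimes\iota^*\mathcal O(ma)$ that does not vanish identically on~$E$. It is semi-invariant with character $(\det\Ad)^m$. By taking residues, we view $\sigma|_E$ as a homogeneous function $\sigma(\Xi,w)$. Here $\Xi$ is a top exterior product of logarithmic tangent vectors at a point $z\in E$, and $w\in\iota(z)$. Let $E'\subset E$ be the invariant open set on which $\sigma\ne0$ and which meets no other component of~$\Delta$.

Suppose that the assertion fails for every $y\in\iota(E)$. For a fixed $\nu$, the lines that violate the inequality form a constructible set. There are only countably many conjugacy classes of cocharacters. So there are a cocharacter $\nu$ and an irreducible locally closed set $Z\subset\iota(E)$, all of whose points violate the inequality for $\nu$, such that $\bH Z$ is dense in $\iota(E)$. Choose an irreducible component $S$ of $E'\cap\iota^{-1}(Z)$ with $\bH S$ dense in~$E$. Let $z\in S$ be a general point and put $y=\iota(z)$. Then
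\[
T_zE=T_zS+(\Lie\bH)z\qquad\text{and}\qquad\fq_yz\subset T_zS .
\]

Choose weight vectors $\xi_j\in\Lie\bH$ that form a basis of a complement of $\gr\fq_y$, and hence of~$\fq_y$. Their weights add up to $\tr(\nu\mid\Lie\bH)-\wt_\nu(\fq_y)$. The tangent vectors $\xi_jz$ are linearly independent. Complete them to a basis of $T_zE$ by vectors $\eta_k\in T_zS$, and let $\Xi$ be the exterior product of this basis.

Since $z$ is general, the rational map $\mathbb A^1\times S\dashrightarrow E$, $(t,z')\mapsto\nu(t)z'$, is regular at $(0,z)$. The preimage of the boundary of $E$ is contained in $\{t=0\}$. So along the curve $\nu(t)z$ the vectors $\nu(t)_*\eta_k$ extend to logarithmic tangent vectors at $t=0$. The vector fields $\xi_j$ are logarithmic, and $\nu(t)_*$ multiplies each of them by $t$ raised to its weight. For $0\ne w\in y$, the vector $\nu(t)w$ has order $\wt_\nu(y)$ in~$t$. Now
\[
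\sigma(\nu(t)_*\Xi,\nu(t)w)=t^{\,m\tr(\nu\mid\Lie\bH)}\,\sigma(\Xi,w)\ne0 .
\]
Comparing orders at $t=0$ gives
\[
\tr(\nu\mid\Lie\bH)\ge\tr(\nu\mid\Lie\bH)-\wt_\nu(\fq_y)+a\wt_\nu(y),
\]
contrary to the choice of~$Z$.
\end{proof}

\section{Destabilizing Lagrangian Subalgebras}\label{sec:lag}

Apply Theorem~\ref{thm:ss} to $\bD$ acting on $Y\supset\fg$. The exponent is $a_0/2$. Boundary points map to Lagrangian subalgebras that meet $\eps\fg$ non-trivially, because $v$ has a pole while one of its coordinates equals~$1$. Theorem~\ref{thm:a0} is therefore a consequence of the following result.

\begin{prop}\label{prop:lag}
Let $\fl\subset\fd$ be a Lagrangian subalgebra with $\fl\cap\eps\fg\ne0$, and let $\fq\subset\Lie\bD$ be its stabilizer. There is a cocharacter $\nu$ of $\bD$ with $\wt_\nu(\fl)>0$ and
\[
\wt_\nu(\fq)-\wt_\nu(\fl)\le\frac{h+4}{5h+2}\,\wt_\nu(\fl).
\]
\end{prop}

\subsection{The choice of the cocharacter}
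Put $\partial=\eps\,d/d\eps$, so that $\Lie\bD=\C\partial\ltimes\fd$. For $g\in\bG\ltimes\fg$ and $\mu\in\ft_\R$ let
\[
f(g,\mu)=\wt_{\partial+\mu}(g\fl)-\tfrac12\langle\mu,\mu\rangle .
\]
The first term is the minimum of finitely many rational affine functions of $\mu$, and only finitely many such minima occur as $g$ varies. So $f$ attains its maximum at a rational~$\mu$. After conjugating $\fl$ we may assume that it does so at $(1,\mu)$. We take for $\nu$ the rational cocharacter $\partial+\mu$ and drop it from the notation. We have $\wt(\fl)\ge f(1,0)=\dim(\fl\cap\eps\fg)>0$.

The cocharacter $\nu$ grades the loop algebra $\hg=\fg[\eps,\eps^{-1}]=\bigoplus_c\hg_c$. We extend $B$ to $\hg$; it pairs $\hg_c$ with $\hg_{1-c}$. Let $*$ be the antilinear anti-involution of $\fg$ that fixes $\ft_\R$ and is $-1$ on a compact form, and put $\eps^*=\eps^{-1}$. The constant term of $\langle\xi,\eta^*\rangle$ is a Hermitian inner product on $\hg$, for which $(\ad\xi)^*=\ad\xi^*$. The symbols $\perp$ and $\ominus$ refer to this inner product. Operators carry the Hilbert--Schmidt norm.

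By a \emph{lattice} we mean a graded subspace $X\subset\hg$ with $X_c=0$ for $c\ll0$ and $X_c=\hg_c$ for $c\gg0$. The preimage $X^0$ of $\gr\fl$ in $\fg[\eps]$ is a lattice. It is a subalgebra and is self-dual for~$B$. Let $M$ be the connected reductive subgroup of the loop group with Lie algebra $\hg_0$; it acts on the set of lattices.

\begin{lem}\label{lem:KN}
The closure of $MX^0$ contains a lattice $X$ whose orthogonal projection $\Pi=\sum_c\Pi_c$ satisfies
\begin{equation}\label{eq:moment}
\tau_X(\eta):=\lim_{u\to0^+}\sum\nolimits_ce^{-uc}\tr(\Pi_c\ad\eta)=0\qquad\text{for all }\eta\in\hg_0 .
\end{equation}
\end{lem}

\begin{proof}
The traces of $\ad\eta$ on $\hg_c$ are periodic in $c$ and add up to $0$ over a period. So, for a large integer $C$, the terms with $c\ge C$ contribute
\[
-\sum\nolimits_{0\le c<1}c\,\tr(\ad\eta\mid\hg_c)
\]
to the limit. This is a rational character of~$M$. Hence $\tau$ is the moment map on a finite product of Grassmannians, for the Pl\"ucker linearization twisted by this character.

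Suppose that $X$ is $\bT$-stable and $\eps^2\fg[\eps]\subset X\subset\fg[\eps]$. Summing a geometric series, we find for $\eta\in\ft$ that
\[
\tau_X(\eta)=\tr(\eta\mid X/\eps^2\fg[\eps])-\langle\mu,\eta\rangle .
\]
The subgroup $P=M\cap\bG(\C[\eps])$ is parabolic in $M$ and contains $\bT$. For $p\in P$ and a cocharacter $\eta$ of $\bT$, the lowest weight of $\eta$ on $pX^0$ is therefore $\wt_\eta(p\gr\fl)-\langle\mu,\eta\rangle$. This is the right derivative of $f(p,\mu+t\eta)$ at $t=0$. It is non-positive, since $f(p,\mu)=f(1,\mu)$ is maximal.

Any two parabolic subgroups share a maximal torus. So it suffices to test the Hilbert--Mumford criterion on cocharacters of $P$, and $X^0$ is semistable. By the Kempf--Ness theorem~\cite{KN}, its orbit closure contains a zero of the moment map.
\end{proof}

Fix this $X$. It is a self-dual subalgebra with the same graded dimensions as $X^0$. Let $Q$ be its normalizer in $\hg$. By self-duality, $Q$ is the annihilator of $[X,X]$ for~$B$.

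Let $\xi\in\hg_c$ and $A=\ad\xi$. Weighting the degree $b$ of the source by $e^{-ub}$, we obtain
\begin{align*}
\|\Pi A\Pi^\perp\|^2-\|\Pi^\perp A\Pi\|^2
&=\lim_{u\to0^+}\sum\nolimits_be^{-ub}\big(e^{uc}\tr(\Pi_bAA^*)-\tr(\Pi_bA^*A)\big)\\
&=c\,\|\xi\|^2+\tau_X([\xi,\xi^*])=c\,\|\xi\|^2 .
\end{align*}
Here we used that the trace of $AA^*$ over one period is $\|\xi\|^2$. If $\xi\in Q$, the second term on the left vanishes. Thus $Q_c=0$ for $c<0$, and $Q_0$ is $*$-stable, hence reductive. As $X\subset Q$ is self-dual, we also have $X_c=0$ for $c<0$ and $X_c=\hg_c$ for $c>1$.

Put $\fr=X_0+X_0^*$. This is an ideal of $Q_0$; let $z$ be the dimension of its center. The algebra $\fr$ preserves $X$, $X^\perp$ and $Q$. It acts as zero on $Q\ominus X$, because $[X_0,Q]\subset X$. By duality,
\[
\dim Q_1/X_1=\dim X_0/[X_0,X_0]\le z .
\]
The graded dimensions of a normalizer can only increase under degeneration. Hence
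\begin{equation}\label{eq:flux}
\wt(\fq)-\wt(\fl)\le z+\sum\nolimits_{0<c<1}c\,\dim Q_c/X_c .
\end{equation}

\subsection{Counting triples}
Setting $\eps=1$ identifies $\fg$ with $\bigoplus_{0\le c<1}\hg_c$. For $0<c<1$, the map $*$ then carries $\hg_c\ominus X_c$ onto $X_{1-c}$. Choose a homogeneous orthonormal basis $\mathcal B=\mathcal B^*$ of $\fg$ which contains bases of $\fr$, of its center, and of the spaces $X_c$ and $Q_c\ominus X_c$ for $0<c<1$. Let $\mathcal U\subset\mathcal B$ be the union of the bases of the spaces $Q_c\ominus X_c$. Define $\phi,\psi\colon\mathcal B\to\R$ by
\[
\phi=\begin{cases}c&\text{on }\hg_c\ominus X_c,\quad 0<c<1,\\ c-1&\text{on }X_c,\quad 0<c<1,\\ 0&\text{on }\hg_0,\end{cases}
\qquad\quad\psi=1_{\mathcal U}-1_{\mathcal U^*}.
\]
Both functions are odd under $*$. The sum in~\eqref{eq:flux} equals $\sum_{\mathcal U}\phi$.

The multiset of degrees of $X$ is $\{\phi(b)+j\mid b\in\mathcal B,\ j\ge1\}$, except that $\dim X_0$ entries $1$ are replaced by~$0$. Removing the degrees of $\eps^2\fg[\eps]$ leaves the weights $w$ of $\gr\fl$. So
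\[
\sum_we^{-uw}=\frac{\sum_{b}e^{-u(\phi(b)+1)}-\tr e^{-u(\ad\mu+2)}}{1-e^{-u}}+(1-e^{-u})\dim X_0 .
\]
Comparing the coefficients of $u$ gives
\begin{equation}\label{eq:wt}
\wt(\fl)=N+\tfrac12\langle\mu,\mu\rangle-\tfrac12\sum\nolimits_{\mathcal B}\phi^2-\dim X_0 .
\end{equation}

Give a triple $(b_1,b_2,b_3)\in\mathcal B^3$ the probability $|\langle[b_1,b_2],b_3\rangle|^2/N$. This distribution is symmetric and $*$-invariant. Its marginals are uniform, since $\|\ad b\|=\|b\|$. For an odd function $\chi$ on $\mathcal B$ put $m_\chi=\sum_b\chi(b)[b,b^*]$. The identity
\[
\|[b_1^*,b_2]\|^2-\|[b_1,b_2]\|^2=\langle[b_1,b_1^*],[b_2,b_2^*]\rangle
\]
shows that $\EE[\chi(b_1)\chi'(b_2)]=-\langle m_\chi,m_{\chi'}\rangle/2N$ for odd $\chi,\chi'$.

The ideals $X_0$ and $X_0^*$ of $Q_0$ are sums of simple ideals and a central subspace. Hence $\sum_j[x_j,x_j^*]=0$ for an orthonormal basis $(x_j)$ of either. As $\hg_1\ominus X_1=\eps X_0^*$, the degrees $0$ and $1$ give no correction in~\eqref{eq:moment}, which therefore says that $m_\phi=0$. Writing $\phi_i=\phi(b_i)$, $\psi_i=\psi(b_i)$ and $\gamma=\phi_1+\phi_2+\phi_3$, we conclude that
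\begin{equation}\label{eq:corr}
\EE[\phi_1^2]=\EE[\phi_1\gamma],\qquad\EE[\psi_1\phi_1]=\EE[\psi_1\gamma],\qquad\EE[\psi_1\psi_2]\le0 .
\end{equation}

\begin{lem}\label{lem:triples}
Every triple of positive probability has the following properties.
\begin{enumerate}
\item $\gamma\in\{-1,0,1\}$.
\item If $b_1\in\mathcal U$, then $\gamma\ge0$.
\item If $b_1,b_2\in\mathcal U$ and $\gamma=0$, then $b_3\in\mathcal U^*$.
\item If $b_1\in\fr$, then $\gamma=0$ and $\psi_1=\psi_2=\psi_3=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The grading forces $\gamma\in\Z$, and $|\gamma|<3$. Suppose that $\gamma=-2$. Lift $b_i$ to $\hg$ in degree $\phi_i+1$. These degrees are positive with sum $1$, so all three lifts lie in~$X$. This contradicts $B([X,X],X)=0$. Applying $*$ excludes $\gamma=2$.

(2) Suppose that $\gamma=-1$. Lift the $b_i$ to degrees $\phi_1$, $\phi_2+1$ and $\phi_3+1$. In the same way we contradict $B([Q,X],X)=0$.

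(3) The bracket $[b_1,b_2]$ lies in $Q$, has degree $\phi_1+\phi_2=\phi(b_3^*)\in(0,1)$, and is not orthogonal to $b_3^*$. Hence $b_3^*\in\mathcal U$.

(4) The operator $\ad b_1$ preserves the eigenspaces of $\phi$ and kills $\mathcal U$ and~$\mathcal U^*$.
\end{proof}

Put $\Theta=\gamma(\psi_1+\psi_2+\psi_3)-(\psi_1\psi_2+\psi_1\psi_3+\psi_2\psi_3)$. By the lemma, the possibilities up to permutation and sign are as follows.
\[
\begin{array}{c|cccccc}
(\psi_1,\psi_2,\psi_3)&(0,0,0)&(1,0,0)&(1,1,0)&(1,1,1)&(1,-1,0)&(1,1,-1)\\\hline
\gamma&0,\pm1&0,1&1&1&0&0\\
\Theta&0&0,1&1&0&1&1
\end{array}
\]
So $\Theta\le1$ and $\gamma^2\le1$. Both vanish on triples that meet $\fr$. Consider the three events that $b_1$ lies in $\fr$, that $b_2$ lies in the center of $\fr$, and that $b_3$ does. They are disjoint, so a triple avoids $\fr$ with probability at most $R/N$, where
\[
R=N-\dim\fr-2z .
\]
From \eqref{eq:corr} we now obtain
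\[
\sum_{\mathcal U}\phi=\frac N2\,\EE[\psi_1\gamma]\le\frac N6\,\EE[\Theta]\le\frac R6,\qquad
\sum_{\mathcal B}\phi^2=\frac N3\,\EE[\gamma^2]\le\frac R3 .
\]

\begin{proof}[Proof of Proposition~\ref{prop:lag}]
Inserting these two estimates into \eqref{eq:flux} and~\eqref{eq:wt} gives
\[
\wt(\fq)-\wt(\fl)\le\tfrac16R+z,\qquad\wt(\fl)\ge\tfrac56R+2z .
\]
The centralizer of the center of $\fr$ is a Levi subalgebra of corank at least $z$ that contains~$\fr$. By~\eqref{eq:LS} it has codimension at least $hz$. Hence $R\ge(h-2)z$, and this is equivalent to $\frac16R+z\le\frac{h+4}{5h+2}\big(\frac56R+2z\big)$.
\end{proof}

\section{Limits of Cartan Subalgebras}\label{sec:cartan}

In this section we prove Theorem~\ref{thm:aT}. By a \emph{limit} we mean a point in the closure of the set of Cartan subalgebras in the Grassmannian of~$\fg$. In the terminology of Iliev and Manivel~\cite{IM}, this closure is the variety of reductions. Limits are abelian of dimension~$r$. In $\mathfrak{sl}_d$, the sum of a limit and the scalars is closed under matrix products. In $\mathfrak{so}_d$ and $\mathfrak{sp}_d$, a limit is closed under cubes. Indeed, these are closed conditions that hold for Cartan subalgebras.

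\subsection{Reduction to nilpotent limits}

\begin{lem}\label{lem:levi}
Let $\fa$ be a limit. There is a Levi subalgebra $\fm$, with center $\mathfrak z$ and simple factors $\fm_j$, such that $\fa=\mathfrak z\oplus\bigoplus_j\fa_j$, where $\fa_j$ is a limit in $\fm_j$ consisting of nilpotent elements. The normalizer of $\fa$ lies in~$\fm$. Moreover, $v_\bT$ has a pole along every boundary divisor of $\bG/\bT$.
\end{lem}

\begin{proof}
The semi-simple parts of the elements of $\fa$ form a toral subalgebra. Its centralizer $\fm$ is the centralizer of the semi-simple part of a general $x\in\fa$, and $\fm$ contains the normalizer of~$\fa$. Take Cartan subalgebras converging to $\fa$, and elements in them converging to~$x$. The map $\bG\times\fm\to\fg$ is submersive at $(1,x)$. So, after conjugating by elements that tend to $1$, we may assume that these elements lie in~$\fm$. They eventually act invertibly on $\fg/\fm$, and then the Cartan subalgebras lie in $\fm$ as well. This gives the decomposition.

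The map $\bG/\bT\to\bG/N_\bG(\bT)$ is finite. So boundary points map to limits that are not Cartan subalgebras. By the decomposition, the Killing form is degenerate on them. Since $v_\bT$ has constant non-zero Killing norm, it must have a pole.
\end{proof}

The simple factors of a Levi subalgebra again have Coxeter number at most~$7$. By Theorem~\ref{thm:ss} and Lemma~\ref{lem:levi}, it remains to prove the following.

\begin{prop}\label{prop:cartan}
Let $h\le7$, and let $\fa$ be a limit consisting of nilpotent elements, with normalizer $\fq$. There is a cocharacter $\nu$ with $\wt_\nu(\fa)>0$ and $3\wt_\nu(\fq)\le7\wt_\nu(\fa)$.
\end{prop}

Let $e\in\fa$ be a general element and $O$ its orbit. We use the standard tables of nilpotent orbits~\cite{CM}.

Suppose first that $\fg$ is $\mathfrak{sl}_d$ or $\mathfrak{sp}_6$ and that $e^2=0$. Polarizing gives $\fa^2=0$. So $\fa$ lies in an abelian nilradical, of dimension at most $\lfloor d^2/4\rfloor$ or $6$, respectively. In both cases this is at most $2r$, and the corresponding fundamental coweight satisfies $\wt(\fq)\le2r=2\wt(\fa)$.

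In all other cases let $\nu$ be the Dynkin cocharacter of~$e$, so that $e$ has weight~$2$. Write $\fg_e(j)$ for the weight spaces of the centralizer of~$e$. Since $\fa\subset\overline O$, we have
\[
\fa\subset[\fg,e]\cap\fg_e=\bigoplus\nolimits_{j\ge1}\fg_e(j).
\]
Put $\fb=\gr\fa$. It is a graded limit containing $e$. Let $b_j=\dim\fb_j$, so that $\sum_jb_j=r$. Let $\ell_j$ be the codimension in $\fg_e(j)$ of the normalizer of $\fb$, and put $\ell=\sum_jj\ell_j$.

If $\xi$ has weight $j$ and normalizes $\fb$, then $[\xi,e]\in\fb_{j+2}$. Since $\sum_jj\dim\fg_e(j)=\dim O$, it follows that
\[
\wt(\fq)\le\dim O-\ell+\sum\nolimits_{j\ge3}(j-2)b_j .
\]
It is therefore enough to show that
\begin{equation}\label{eq:Sigma}
\Sigma:=14r-3\dim O-7b_1+4\sum\nolimits_{j\ge3}(j-2)b_j+3\ell\ \ge\ 0 .
\end{equation}
For regular $e$ we have $\fb=\fg_e$ and $\wt(\fa)=\dim O$, so that $\wt(\fq)\le2\wt(\fa)$. We assume from now on that $e$ is not regular. For classical types, $\fg_e(1)=0$ unless two Jordan blocks of $e$ have sizes differing by~$1$.

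\subsection{Types $B_2$, $G_2$, $B_3$, $C_3$ and $D_4$}
As $b_1\le r-1$, inequality \eqref{eq:Sigma} holds if $3\dim O\le7(r+1)$. If $\fg_e(1)=0$, it holds for $3\dim O\le14r$. If moreover $\fg$ is classical and $e^3\ne0$, then $b_6\ge1$, and it holds for $3\dim O\le14r+16$. These remarks dispose of all orbits but three.

\emph{The subregular orbit of $G_2$.} Here $\dim O=10$, and $\fg_e=\fg_e(2)\oplus\fg_e(4)$ has graded dimensions $3$ and~$1$. The bracket is a non-degenerate form on $\fg_e(2)/\C e$. Either $b_4=1$, or $b_2=2$ and $\ell_2=1$. In both cases $\Sigma=-2+8b_4+3\ell\ge0$.

\emph{The orbits $(3,2,2)$ in $B_3$ and $(3,2,2,1)$ in $D_4$.} Here $14r-3\dim O$ is $6$ and $8$, respectively. The space $\fg_e(1)$ links the two blocks of size $2$ with the odd blocks. It has dimension $2$, respectively $4$, and it is symplectic with $\fb_1$ isotropic. Let $0\ne x\in\fb_1$. Then $[\fg_e(2),x]\ne0$: use the part of $e$ on the blocks of size $2$ if $x$ involves the block of size $3$, and otherwise the element that links the two odd blocks. So $b_3\ge1$ or $\ell\ge2$.

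This settles all cases except that of $D_4$ with $b_1=2$, $b_3=1$ and $\fb_2=\C e$. In that case $[\fg_e(1),x]$ contains an element that links the two odd blocks. Hence $\ell\ge1$ and $\Sigma\ge8-14+4+3>0$.

\subsection{Type $A_{d-1}$ with $d\le7$}
Let $p\ge3$ be the size of the largest Jordan block of~$e$. The algebra $\fb$ is closed under multiplication by $e$ and contains $e,\dots,e^{p-1}$. We complete these powers to a homogeneous basis by $d-p$ \emph{extra} elements. Then $\Sigma-3\ell$ is the sum of
\[
\Sigma_0=14(d-1)+4(p-1)(p-2)-3\dim O
\]
and of a contribution from each extra element. That contribution is $-7$ in weight $1$, and $4(j-2)$ in weight $j\ge2$. The values of $\Sigma_0$ are as follows.
\begin{gather*}
\begin{array}{c|cccccccccc}
e&31&41&32&311&51&42&411&33&321&3111\\\hline
\Sigma_0&20&26&16&22&34&16&22&6&12&24
\end{array}\\
\begin{array}{c|cccccccccc}
e&61&52&511&43&421&4111&331&322&3211&31111\\\hline
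\Sigma_0&44&18&24&0&6&18&-4&2&8&26
\end{array}
\end{gather*}
Maps in $\fg_e$ between blocks of sizes $m$ and $m'$ have weights $|m-m'|,|m-m'|+2,\dots,m+m'-2$. Multiplication by $e$ moves along this string. Let $W\subset\fg_e(1)$ consist of the maps between blocks of sizes $2$ and~$1$; it is the kernel of multiplication by $e$ on $\fg_e(1)$. Let $e_m$ be the part of $e$ on the blocks of size~$m$. When there is a single block of size $2$, the bracket $W\times W\to\C e_2$ is non-degenerate. Only seven partitions have $\Sigma_0<0$ or $\fg_e(1)\ne0$.

\emph{Partition $32$.} There are two extra elements, so $\Sigma\ge16-14$.

\emph{Partition $43$.} We have $b_3,b_5\ge b_1$, so $\Sigma\ge(-7+4+12)b_1\ge0$.

\emph{Partition $321$.} We have $b_3\ge b_1-1$ and $b_1+b_3\le3$. Hence $b_1\le2$, and $\Sigma\ge8-3b_1>0$.

\emph{Partition $421$.} We have $b_1\le1$. Suppose that $b_1=1$. Multiplication by $e$ has a one-dimensional kernel on $\fg_e(2)$, so $b_2=3$ would force $b_4\ge2$. Thus some extra element has weight at least $3$, and $\Sigma\ge6-7+4$.

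\emph{Partition $331$.} If $b_4=1$, then $b_2=5$. Then $\fb$ contains the whole four-dimensional kernel of multiplication by $e$ on $\fg_e(2)$, which is not commutative. So $b_4\ge2$ and $\Sigma\ge-4+8$.

\emph{Partition $322$.} We have $b_3\ge b_1$ and $b_1+b_3\le4$, and we may assume that $b_1\ge1$. Let $0\ne x\in\fb_1$. Bracketing $x$ with the maps of weight $2$ among the blocks of size $2$ gives $\dim[\fg_e(2),x]\ge2$. So if $b_1=1$, then $b_3\ge2$ or $\ell\ge2$, and $\Sigma>0$.

If $b_1=2$, then $b_3=2$ and $\fb_2=\C e$. After transposing if necessary, $x$ has a non-zero component leaving the block of size~$3$. Let $\xi\ne0$ lie in the two-dimensional space of weight-one maps into that block. On the two blocks of size $2$, the bracket $[\xi,x]$ is $e_2$ times a matrix of rank one, so it is not a multiple of~$e$. Hence $\ell\ge2$ and $\Sigma\ge2-14+8+6$.

\emph{Partition $3211$.} We may assume that $b_1\ge2$. Put $w=\dim(\fb\cap W)$. Then $w\le2$, $b_3\ge b_1-w$ and $b_1+b_3\le4$, so $b_1\le3$.

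Suppose that $e_2\in\fb$. The map $\ad e_2\colon\fg_e(1)\to\fg_e(3)$ has kernel $W$ and rank~$2$. So $b_1=2$ and $\ell\ge2-b_3$, whence $\Sigma\ge8-14+4b_3+3(2-b_3)\ge0$.

Suppose that $e_2\notin\fb$. An element of $W$ that normalizes $\fb$ commutes with $\fb\cap W$, so $\ell\ge w$. If $b_1=2$, this gives $\Sigma\ge8-14+4(2-w)+3w\ge0$. If $b_1=3$, then $b_3=1$ and $\fb_2=\C e$. The difference between the coefficients of $e_2$ and $e_3$ in the bracket is a non-degenerate form on $\fg_e(1)$. Elements that normalize $\fb$ are orthogonal to $\fb_1$ for this form. So $\ell\ge3$ and $\Sigma\ge8-21+4+9=0$.

\medskip
This proves \eqref{eq:Sigma} in all cases. Proposition~\ref{prop:cartan} and Theorem~\ref{thm:aT} follow. \qed

\begin{thebibliography}{AKOV2}

\bibitem[AA1]{AA1} Aizenbud, A.; Avni, N.; \emph{Representation growth and rational singularities of the moduli space of local systems.} Invent. Math. 204 (2016), 245--316.

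\bibitem[AA2]{AA2} Aizenbud, A.; Avni, N.; \emph{Counting points of schemes over finite rings and counting representations of arithmetic lattices.} Duke Math. J. 167 (2018), 2721--2743.

\bibitem[A]{A} Avni, N.; \emph{Arithmetic groups have rational representation growth.} Ann. of Math. 174 (2011), 1009--1056.

\bibitem[AKOV1]{AKOV1} Avni, N.; Klopsch, B.; Onn, U.; Voll, C.; \emph{Representation zeta functions of compact $p$-adic analytic groups and arithmetic groups.} Duke Math. J. 162 (2013), 111--197.

\bibitem[AKOV2]{AKOV} Avni, N.; Klopsch, B.; Onn, U.; Voll, C.; \emph{Arithmetic groups, base change, and representation growth.} Geom. Funct. Anal. 26 (2016), 67--135; arXiv:1110.6092.

\bibitem[B]{B} Budur, N.; \emph{Rational singularities, quiver moment maps, and representations of surface groups.} Int. Math. Res. Not. IMRN (2021).

\bibitem[CT]{CT} Chambert-Loir, A.; Tschinkel, Y.; \emph{On the distribution of points of bounded height on equivariant compactifications of vector groups.} Invent. Math. 148 (2002), 421--452.

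\bibitem[CM]{CM} Collingwood, D.; McGovern, W.; \emph{Nilpotent orbits in semisimple Lie algebras.} Van Nostrand Reinhold, New York, 1993.

\bibitem[D]{D} Denef, J.; \emph{On the degree of Igusa's local zeta function.} Amer. J. Math. 109 (1987), 991--1008.

\bibitem[EL]{EL} Evens, S.; Li, Y.; \emph{Abelian ideals and the variety of Lagrangian subalgebras.} J. Pure Appl. Algebra 225 (2021).

\bibitem[G]{G} G\'erardin, P.; \emph{Weil representations associated to finite fields.} J. Algebra 46 (1977), 54--101.

\bibitem[H]{H} Hadas, I.; \emph{Spectral equivalence of smooth group schemes over principal ideal local rings.} arXiv:2207.05830.

\bibitem[HSS]{HSS} Herbig, H.-C.; Schwarz, G.\,W.; Seaton, C.; \emph{When does the zero fiber of the moment map have rational singularities?} arXiv:2108.07306.

\bibitem[IM]{IM} Iliev, A.; Manivel, L.; \emph{Varieties of reductions for $\mathfrak{gl}_n$.} In: Projective varieties with unexpected properties, de Gruyter, Berlin, 2005.

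\bibitem[J]{J} Jaikin-Zapirain, A.; \emph{Zeta function of representations of compact $p$-adic analytic groups.} J. Amer. Math. Soc. 19 (2006), 91--118.

\bibitem[K]{K} Kempf, G.; \emph{Instability in invariant theory.} Ann. of Math. 108 (1978), 299--316.

\bibitem[KN]{KN} Kempf, G.; Ness, L.; \emph{The length of vectors in representation spaces.} Lecture Notes in Math. 732, Springer, 1979, 233--243.

\bibitem[Ko]{Ko} Kostant, B.; \emph{Eigenvalues of a Laplacian and commutative Lie subalgebras.} Topology 3 (1965), suppl.~2, 147--159.

\bibitem[LaS]{LaS} Landazuri, V.; Seitz, G.; \emph{On the minimal degrees of projective representations of the finite Chevalley groups.} J. Algebra 32 (1974), 418--443.

\bibitem[LL]{LL} Larsen, M.; Lubotzky, A.; \emph{Representation growth of linear groups.} J. Eur. Math. Soc. 10 (2008), 351--390.

\bibitem[LS]{LS} Liebeck, M.; Shalev, A.; \emph{Character degrees and random walks in finite groups of Lie type.} Proc. London Math. Soc. 90 (2005), 61--86.

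\bibitem[P]{P} Paul, S.\,T.; \emph{A numerical criterion for K-energy maps of algebraic manifolds.} Preprint, 2012.

\bibitem[Z]{Z} Zordan, M.; \emph{Poincar\'e series of Lie lattices and representation zeta functions of arithmetic groups.} arXiv:1704.04165.

\end{thebibliography}
\end{document}
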